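\documentclass[10pt,a4paper]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathrm{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dd}{\mathfrak{d}}

\title{Uniqueness of Schwarzschild--de Sitter black holes of small mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

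\begin{document}

\begin{abstract}
We prove a black hole uniqueness theorem for the static vacuum Einstein equations with positive cosmological constant in $3+1$ dimensions. A solution with exactly two horizons, one of which has area close enough to that of the de Sitter horizon, is Schwarzschild--de Sitter. In the orientable case the same holds if one horizon is larger than the Nariai horizon and the other has much greater surface gravity. We assume no symmetry, no curvature bound and no condition on the critical set of the potential.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the uniqueness problem for static solutions
\[
\hat M=\R\times M,\qquad \hat g=-u^2\,\di t\otimes\di t+g
\]
of the vacuum Einstein equations $\Ric_{\hat g}=\Lambda\hat g$ with $\Lambda>0$ and $\dim M=3$. We normalize $\Lambda=3$.

\begin{definition}
A \emph{vacuum static triple} $(M,g,u)$ consists of a compact connected Riemannian $3$-manifold with boundary and a smooth function $u$, positive in the interior and zero on $\partial M$, such that
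\begin{equation}\label{static}
\Hess u=u(\Ric-3g),\qquad \Delta u=-3u .
\end{equation}
The components of $\partial M$ are the \emph{horizons}. Each is totally geodesic, and on each $|\nabla u|$ is a positive constant $\kappa$, its \emph{surface gravity}.
\end{definition}

The classical examples are the unit hemisphere (de Sitter), with one horizon of area $4\pi$, the cylinder (Nariai), with two horizons of area $4\pi/3$, and the Schwarzschild--de Sitter triples
\[
g=\frac{\di r^2}{u^2}+r^2g_{\mathbb S^2},\qquad u^2=1-r^2-\frac{2m}{r},\qquad 0<m<3^{-3/2}.
\]
The latter have a black hole horizon $\Sigma_b$ and a cosmological horizon $\Sigma_c$, with $|\Sigma_b|<4\pi/3<|\Sigma_c|$. As $m\to0$ we have $|\Sigma_c|\to4\pi$ and $\kappa_b/\kappa_c\to\infty$. We identify triples whose potentials are proportional.

Boucher, Gibbons and Horowitz \cite{BGH} asked to what extent these examples are unique. They and Shen \cite{Shen} proved that a connected horizon has area at most $4\pi$, with equality only for the hemisphere. Colombo, Freitas, Mari and Rigoli \cite{CFMR} extended this inequality to sub-static spaces. For solutions containing a black hole, the basic question is whether Israel's theorem \cite{Israel,Robinson} survives when $\Lambda>0$:
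\begin{quote}
\textit{Must a static vacuum solution with one black hole horizon and one cosmological horizon be Schwarzschild--de Sitter?}
\end{quote}
The answer is affirmative for locally conformally flat metrics, by Kobayashi \cite{Kob} and Lafontaine \cite{Laf}. Borghini and Mazzieri \cite{BM}, and Borghini, Chru\'sciel and Mazzieri \cite{BCM}, proved uniqueness when the maximum set of $u$ separates $M$ and the virtual masses of the two sides are suitably related. Hintz \cite{Hintz} proved it among metrics close, in a strong norm, to a fixed member of the family. The number of black holes must play a role: static binaries were found numerically in \cite{DGSW}, and solutions with more than two horizons are constructed in \cite{LR,Ozuch,many}.

We answer the question for small mass, with no further hypothesis.

\begin{theoremletter}\label{thmA}
There is $\eps>0$ with the following property. If a vacuum static triple has exactly two horizons, and one of them has area greater than $4\pi-\eps$, then it is Schwarzschild--de Sitter.
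\end{theoremletter}

The smallness can also be imposed on the black hole alone.

\begin{theoremletter}\label{thmB}
For every $\delta>0$ there is $C_\delta$ with the following property. If an orientable vacuum static triple has exactly two horizons $\Sigma_b,\Sigma_c$, and
\[
|\Sigma_c|\ge\frac{4\pi}{3}+\delta,\qquad \kappa_b\ge C_\delta\,\kappa_c ,
\]
then it is Schwarzschild--de Sitter.
\end{theoremletter}

Both proofs proceed through the \emph{tidal tensor} $W\doteq2g-\Ric$. Its eigenvalues on Schwarzschild--de Sitter are $mr^{-3}(2,-1,-1)$. We show that $W$ has this sign pattern at every point, and then apply the following static version of a theorem of Wu \cite{Wu} and LeBrun \cite{LeBrun}.

\begin{theoremletter}\label{thmC}
A vacuum static triple with $\det W>0$ everywhere is locally conformally flat.
\end{theoremletter}

We add a few comments.
\begin{itemize}
\item The hypotheses involve only areas and surface gravities. The shape and position of the black hole, and the topology of $M$, are determined in the course of the proof. The limit $m\to0$ is singular, so local uniqueness near a fixed metric does not apply.
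\item The sign of $\det W$ is delicate because $W$ tends to zero away from the black hole. We identify its leading term at every scale between the black hole and the cosmological horizon.
\item The constants are obtained by compactness and are not explicit. We do not settle the question for all masses. Nor do we settle the Cosmic No-Hair Conjecture for simply connected triples with one horizon, discussed in \cite{Ambrozio,CFMR}.
\end{itemize}

Section 2 collects identities and a priori estimates. Sections 3 and 4 describe the geometry far from the black hole and close to it. Section 5 determines the sign of $\det W$. Theorems \ref{thmC} and \ref{thmA} are proved in Section 6, and Theorem \ref{thmB} in Section 7.

\section{Preliminaries}

\subsection{Basic identities}
Solutions of \eqref{static} are real analytic. The tensor $W$ is trace-free and divergence-free, and $\Hess u=-u(W+g)$. Set $P=|\nabla u|^2+u^2$. Let $\nu$ be the inward unit normal of a horizon and $K$ its Gauss curvature. Then
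\begin{equation}\label{shen}
\nabla P=-2uW(\nabla u),\qquad \diver(u^{-1}\nabla P)=2u|W|^2,\qquad K=1+W(\nu,\nu).
\end{equation}
The middle identity is Shen's. It implies that $P$ is at most the square of the largest surface gravity. Since $|W(\nabla u)|^2\le\frac23|W|^2|\nabla u|^2$, the function $w=P^{1/4}$ satisfies
\begin{equation}\label{rob}
\diver(u^{-1}\nabla w)=\dd\doteq\frac{u}{4P^{3/4}}\Big(2|W|^2-\frac{3|W(\nabla u)|^2}{P}\Big)\ge0,
\qquad \frac{\partial_\nu w}{u}\Big|_{\partial M}=-\frac{K-1}{2\sqrt\kappa}.
\end{equation}
We shall often replace $g$ by $s^{-2}g$ and multiply $u$ by a constant. The equations then become $\Hess u=-u(W+\lambda g)$ and $\Delta u=-3\lambda u$, with $\lambda=s^2$. The identities above persist with $P=|\nabla u|^2+\lambda u^2$ and with $K-\lambda$ in place of $K-1$.

Let $\bar g=u^{-2}g$ be the optical metric and $v=1/u$. The Ricci identity for $\Hess u$ shows that the endomorphism $T=u^3W$ is a trace-free Codazzi tensor for $\bar g$. Let $\bar K$ be the symmetric endomorphism for which $\bar K(n,n)$ is the $\bar g$-sectional curvature of $n^\perp$. The conformal change formulas and \eqref{shen} give
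\begin{equation}\label{optical}
\bar K=2vT-P\,\mathrm{Id},\qquad \di P=2T(\di v).
\end{equation}

The \emph{lift} $h=u^2\di\theta^2+g$ on $\mathbb S^1\times M$ is an Einstein metric with $\Ric_h=3h$. It closes up smoothly at a given horizon when $\theta$ has period $2\pi/\kappa$; see \cite{Ambrozio}. Its self-dual Weyl tensor is identified with $W$. On invariant functions its Laplacian is $\Delta_\mu=u^{-1}\diver(u\nabla\,\cdot\,)$, where $\di\mu=u\,\di x$. The inequality of Gursky and LeBrun \cite{GL} reads, in the weak sense,
\begin{equation}\label{kato}
\Delta_\mu f\ge\Big(2-\frac{\sqrt6}{3}|W|\Big)f,\qquad f=|W|^{1/3}.
\end{equation}
Elliptic estimates at a horizon are always understood on the corresponding smooth lift.

\subsection{Comparison and regularity}
The interior of $M$ is geodesically convex. The $4$-dimensional Bakry--\'Emery tensor of $\mu$ is $\Ric-u^{-1}\Hess u=3g$. Hence $(M,g,\mu)$ is an $\mathrm{RCD}(3,4)$ space. In particular $\diam M\le\pi$, the measure $\mu$ is doubling, and distance functions satisfy $\Delta_\mu r\le3/r$.

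Let $V_0(s)$ be the $\mu$-measure of a ball of radius $s$ centred on the boundary of the hemisphere, normalized by $\kappa=1$. Thus $V_0(\pi)=4\pi/3$. If $x$ lies on a horizon $\Sigma_k$, the Bishop--Gromov theorem shows that $\mu(B_s(x))/(\kappa_kV_0(s))$ is nonincreasing, and this ratio tends to $1$ as $s\to0$. Integrating $\Delta u=-3u$, we obtain
\begin{equation}\label{bishop}
\sum_i\kappa_i|\Sigma_i|=3\mu(M)\le4\pi\kappa_k\qquad\text{for every }k.
\end{equation}

The following estimate goes back to Anderson \cite{Anderson}:
\begin{equation}\label{interior}
|\nabla\ln u|^2+|\Rm|\le C\dist(\cdot,\partial M)^{-2},
\end{equation}
with the corresponding bounds for all derivatives. Indeed, Bochner's formula gives $\frac12\Delta_\mu|\nabla\ln u|^2\ge|\nabla\ln u|^4$, and the usual cut-off argument bounds the gradient. The metric $u^2g$ has Ricci tensor $2\,\di\ln u\otimes\di\ln u+6g$, which determines its full curvature. Elliptic estimates on local covers give the rest.

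\begin{lemma}\label{ale}
\begin{itemize}
\item[(i)] Let a flat cone $(\R^4\setminus0)/\Gamma$, with $\Gamma$ finite and acting freely, carry a non-trivial isometric circle action. If the action is free outside its fixed set and has hypersurface-orthogonal generator, then $\Gamma$ is trivial.
\item[(ii)] A complete solution with $\lambda=0$, non-empty boundary, equal surface gravities and $\mu(B_s)\ge cs^4$ is flat.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The generator lifts to a linear rotation commuting with $\Gamma$. Being hypersurface-orthogonal, it rotates a single $2$-plane $\Pi$. The group $\Gamma$ acts freely on the unit circles of both $\Pi$ and $\Pi^\perp$, and acts on $\Pi$ by rotations. If $\Gamma\ne\{1\}$, the orbits in $\Pi$ close up before the generic ones, a contradiction.

(ii) The lift is complete and Ricci-flat, with Euclidean volume growth, so it is ALE \cite{CN,BKN}. The circle action has a fixed point. Its generator $\xi$ has bounded gradient, because $|\nabla^2\xi|\le C|\Rm||\xi|$. Hence on rescaled annuli the actions converge smoothly to an action on the cone at infinity. Nearby actions of a compact group are conjugate, so (i) applies. The cone is therefore $\R^4$, and Bishop's theorem gives flatness.
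\end{proof}

\begin{lemma}\label{bdry}
Let $\partial M=\Sigma_b\sqcup\Sigma_c$, with $\kappa_c=1$ and $|\Sigma_c|\ge1$. There are universal constants $C,c>0$ such that $|\Rm|\le C\dist(\cdot,\Sigma_b)^{-2}$, and such that $\partial M\not\subset B_c(x)$ for every $x\in\Sigma_c$.
\end{lemma}

\begin{proof}
By \eqref{bishop} and Bishop--Gromov, $\mu(B_s)\ge cs^4$ for all balls with $s\le\pi$. If the curvature bound failed, point selection would produce a complete, non-flat, non-collapsed limit of bounded curvature that does not see $\Sigma_b$. It has non-empty boundary by \eqref{interior}. This contradicts Lemma \ref{ale}.

For a cut-off function $\chi$, integration by parts gives
\begin{equation}\label{flux}
\sum_i\kappa_i\int_{\Sigma_i}\chi=3\int\chi\,\di\mu-\int\langle\nabla\chi,\nabla\ln u\rangle\di\mu .
\end{equation}
Suppose $\partial M\subset B_s(x)$. Take $\chi=1$ on $B_{2s}(x)$ and $\chi=0$ outside $B_{3s}(x)$. Then \eqref{interior} and $\mu(B_{3s}(x))\le Cs^4$ give $1\le Cs^2$.
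\end{proof}

\subsection{Maximum principles}
Below, $\partial_0\Omega$ denotes the topological boundary of a subset $\Omega\subset M$.

\begin{lemma}\label{sup}
Let $\Omega$ be compact, and suppose that $s\le\dist(z,\cdot)\le Ls$ on $\Omega$ for some $z\in M$. Then $\max_\Omega u\le e^{L^5s^2}\max_{\partial_0\Omega}u$.
\end{lemma}

\begin{proof}
With $r=\dist(z,\cdot)$ we have $\Delta_\mu r^{-3}\ge3r^{-5}$ in the barrier sense, while $\Delta_\mu\ln u=-3$. So $\ln u+(Ls)^5r^{-3}$ is subharmonic on $\Omega$. It tends to $-\infty$ at $\partial M$.
\end{proof}

The next lemma is a local, non-sharp form of the gradient estimates in \cite{BM}.

\begin{lemma}\label{hopf}
Let $\Omega$ be a compact neighbourhood of a horizon $\Sigma$ with surface gravity $\kappa$. Suppose that $u\le b\le\kappa/8$ on $\Omega$, and that $P\le\kappa^2/256$ on $\partial_0\Omega$ and on $\Omega\cap(\partial M\setminus\Sigma)$. Then $K\ge\kappa^2/b^2$ on $\Sigma$, and so $\diam\Sigma\le\pi b/\kappa$.
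\end{lemma}

\begin{proof}
Let $F=w+\frac{\sqrt\kappa}{4}\big(u^2/b^2+u^4/b^4\big)$. It equals $\sqrt\kappa$ on $\Sigma$ and is smaller on the rest of the boundary of $\Omega$. Where $F\ge\sqrt\kappa$ we have $P\ge\kappa^2/16$, so $|\nabla u|^2\ge3b^2$. At such interior points
\[
u\diver\Big(u^{-1}\nabla\Big(\frac{u^2}{b^2}+\frac{u^4}{b^4}\Big)\Big)=\frac{u^2}{b^4}\big(8|\nabla u|^2-6b^2-12u^2\big)>0 .
\]
By \eqref{rob}, $F$ attains its maximum on $\Sigma$. Hence $u^{-1}\partial_\nu F\le0$ there, which says that $K-1\ge\kappa^2/b^2$.
\end{proof}

Let $\lambda_1(\Sigma)$ be the first eigenvalue of the Jacobi operator $-\Delta+K-3$ of a horizon.

\begin{lemma}\label{frankel}
If $\partial M=\Sigma_b\sqcup\Sigma_c$, then $\lambda_1(\Sigma_b)/\kappa_b+\lambda_1(\Sigma_c)/\kappa_c\ge0$. Consequently, if $\kappa_c=1$ and $|\Sigma_c|\ge4\pi/3+\delta$, then
\[
\lambda_1(\Sigma_b)\ge c_\delta\kappa_b,\qquad \diam\Sigma_b\le C_\delta\kappa_b^{-1/2}.
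\]
\end{lemma}

\begin{proof}
This is Frankel's argument. Push each horizon inward by $\tau$ times its positive first eigenfunction. The resulting surfaces have $H/u=\lambda_1/\kappa+o(1)$ as $\tau\to0$, with respect to the inward normal. Join them by a shortest $\bar g$-geodesic. The quantity $H/u$ is nonincreasing along the optical normal flow \cite{Brendle,BF,CFMR}, so the second variation gives the first claim.

Testing with constants gives $\lambda_1(\Sigma_c)\le4\pi/|\Sigma_c|-3\le-c_\delta$. Finally, a closed surface with $\lambda_1(-\Delta+K)\ge\ell>0$ has diameter at most $C\ell^{-1/2}$, by \cite{SY}.
\end{proof}

\section{The geometry far from the black hole}

In Sections 3--5 we consider a sequence of triples with
\[
\partial M=\Sigma_b\sqcup\Sigma_c,\qquad\kappa_c=1,\qquad|\Sigma_c|\to4\pi .
\]
We omit the index and pass to subsequences freely. We write $a\ll b$ for $a/b\to0$. Fix $p\in\Sigma_b$ and set
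\[
\varrho=\dist(p,\cdot),\qquad d=\dist(\Sigma_b,\Sigma_c).
\]
By \eqref{bishop} we have $\liminf\kappa_b\ge1$, $|\Sigma_b|\to0$, and
\begin{equation}\label{maxvol}
\mu(B_s(x))/V_0(s)\to1\qquad\text{uniformly for }x\in\Sigma_c,\ 0<s\le\pi .
\end{equation}

\begin{lemma}\label{hot}
We have $\kappa_b\to\infty$ and $\diam\Sigma_b\to0$.
\end{lemma}

\begin{proof}
By Lemma \ref{frankel} it suffices to prove the first claim. That lemma also gives $\lambda_1(\Sigma_b)>0$, so $\Sigma_b$ has positive Euler characteristic. Since $|\Sigma_b|\to0$, the curvature is unbounded along the sequence.

Suppose that $\kappa_b$ is bounded, and rescale at a maximum point of $|\Rm|$, keeping the surface gravities fixed. The limit is complete and non-flat, and satisfies $\mu(B_s)\ge cs^4$. It has non-empty boundary by \eqref{interior}. If some boundary point comes from $\Sigma_c$, then \eqref{maxvol} gives equality in Bishop's inequality for the lift at that point. The limit is then flat near that point, hence everywhere. Otherwise it is flat by Lemma \ref{ale}. Both cases are contradictory.
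\end{proof}

Let $\mathbb M_\lambda$ be the hemisphere of curvature $\lambda$ if $\lambda>0$, and the Euclidean half-space if $\lambda=0$. We equip it with the standard potential, normalized by $\kappa=1$. Its optical metric is $\HH^3$.

\begin{lemma}\label{outer}
Let $s\le\pi$ satisfy $\diam\Sigma_b\ll s$ and $d\le Cs$. Then $(M,s^{-2}g,u/s,p)$ subconverges to $(\mathbb M_\lambda,p)$, where $\lambda=\lim s^2$. The convergence is smooth, up to the boundary, away from $p$.
\end{lemma}

\begin{proof}
By Lemma \ref{bdry} and the connectedness of $\Sigma_c$, there is $x\in\Sigma_c$ whose distance from $\Sigma_b$ is comparable to $s$. Near $x$ the rescaled lifts have bounded curvature and do not collapse. By \eqref{maxvol} they converge there to a metric of constant curvature.

Let $X$ be the measured Gromov--Hausdorff limit, which is an $\mathrm{RCD}(3\lambda,4)$ space. Equality holds in the Bishop--Gromov inequality at $x$ for all radii. Hence $X$ is a metric measure cone with vertex $x$ if $\lambda=0$ \cite{DG}, and a spherical suspension with pole $x$ if $\lambda>0$ \cite{Ketterer}. Such a space is determined by a neighbourhood of $x$, so $X=\mathbb M_\lambda$.

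In particular $X\setminus\{p\}$ is connected. On its compact subsets the curvature is bounded by Lemma \ref{bdry}. Non-collapsing and the bounds for $u$ therefore propagate from $x$, and the convergence is smooth.
\end{proof}

\begin{lemma}\label{small}
We have $\diam\Sigma_b\ll d$.
\end{lemma}

\begin{proof}
Suppose instead that $D=\diam\Sigma_b\ge cd$. Choose $s$ with $D\ll s\ll\min\{1,\kappa_bD\}$. By Lemma \ref{outer}, $u\le Cs$ and $P\le C$ on $\{\varrho=s\}$. By Lemma \ref{sup}, $u\le Cs$ on $\{\varrho\le s\}$. Lemma \ref{hopf} now gives $D\le Cs/\kappa_b\ll D$, which is absurd.
\end{proof}

Thus Lemma \ref{outer} applies at every scale $s\ge cd$. At this stage we still allow $d\to0$.

\section{The geometry near the black hole}

\begin{definition}
A radius $s$ is \emph{$\eta$-good} if $\Sigma_b\subset B_{\eta s}(p)$ and the following holds after rescaling $g$ by $s^{-2}$. A neighbourhood of $\{\frac12\le\varrho\le4\}$ has a chart in which $g$ is $\eta$-close in $C^4$ to the Euclidean metric, $\varrho$ is $\eta$-close to $|x|$, and $\|\nabla\ln u\|_{C^3}<\eta$.
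\end{definition}

On a union of consecutive good annuli, patching the functions $|x|$ gives a smooth function $\rho$, comparable to $\varrho$, with
\begin{equation}\label{rho}
\big||\nabla\rho|-1\big|+\big|\Hess(\rho^2/2)-g\big|\le C\eta .
\end{equation}

\begin{proposition}\label{near}
Let $m=\sqrt{|\Sigma_b|/16\pi}$. Then $m\ll d$, and $(M,m^{-2}g,p)$ converges smoothly, up to the boundary, to the Schwarzschild exterior of mass one. For every small $\eta$ there are $R,a>0$ such that eventually all radii in $[Rm,ad]$ are $\eta$-good.
\end{proposition}

\begin{proof}
Fix a small $\eta$. By Lemmas \ref{outer} and \ref{small} there is $a>0$ such that, for each fixed $a'\in(0,a)$, all radii in $[a'd,ad]$ are eventually $\eta$-good. Let $t$ be the least number such that all radii in $(t,ad]$ are $\eta$-good. Then $0<t\ll d$, and $t$ is not $\eta/2$-good.

Rescale $g$ by $t^{-2}$, and normalize $u$ at a point with $\varrho=t$. Now $\lambda=t^2\to0$, and $\Sigma_c$ escapes to infinity. The limit $X$ is an $\mathrm{RCD}(0,4)$ space. Let $Z\subset X$ be the compact limit of $\Sigma_b$, and $X^0$ the unbounded component of $X\setminus Z$. By \eqref{interior} the convergence is smooth on $X^0$, and the limit solves the equations with $\lambda=0$. It suffices to show that the rescaled manifolds converge smoothly to a Schwarzschild exterior, since $t$ is then comparable to $m$.

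\medskip
\noindent\textbf{Step 1}: the end of $X^0$.

By \eqref{rho}, for small $\eta$ the function $\rho^{-3/4}$ is a supersolution on the end both for $\Delta$ and for $\diver(u^{-1}\nabla\,\cdot\,)$. The function $w=|\nabla u|^{1/2}$ is a subsolution of the second operator, and $w=O(\rho^{-1/2+C\eta})$ tends to zero. Hence $|\nabla u|=O(\rho^{-3/2})$.

Since $u\ge c\rho^{-C\eta}$, it follows that $u$ tends to a positive constant, which we normalize to be $1$. Elliptic estimates give $\Ric=u^{-1}\Hess u=O(\rho^{-5/2})$. So the blow-downs of the end are $\R^3\setminus0$. Lemma \ref{sup}, applied before taking the limit, gives $u\le1$ on $X^0$.

Suppose $u\not\equiv1$. Then $1-u$ is positive and harmonic. By Harnack's inequality and comparison with $\rho^{-3/4}$, its normalized blow-downs are positive multiples of $1/|x|$. Its flux is constant, so there is $\mm>0$ such that
\begin{equation}\label{asym}
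R(1-u)\to\mm/|x|\quad\text{smoothly on the rescaled annuli of radius }R\to\infty .
\end{equation}

\medskip
\noindent\textbf{Step 2}: the case $u\equiv1$ does not occur.

In this case $X^0$ is flat, and its end is the exterior of a Euclidean ball. Solving a Poisson equation with compactly supported data, we find a harmonic function $\phi$ on $X$ with $\phi-x_1\to0$ at infinity. By Bochner's inequality $|\nabla\phi|^2$ is subharmonic. It tends to $1$ at infinity, so $\phi$ is $1$-Lipschitz. Consequently a straight line in the end, parallel to the $x_1$-axis, is a line of $X$, and $X$ splits \cite{Gigli}. Translation along the splitting moves any point into the end. Therefore $X=\R^3$.

Before the limit we have $u\le\kappa_b\dist(\cdot,\Sigma_b)$. Since $X^0$ contains points arbitrarily close to $Z$, the rescaled surface gravity tends to infinity. Lemmas \ref{sup} and \ref{hopf} then show that $Z=\{p\}$. The convergence is thus smooth on $\R^3\setminus\{p\}$, and $t$ is eventually $\eta/2$-good. This is a contradiction.

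\medskip
\noindent\textbf{Step 3}: Robinson's argument \cite{Robinson}.

Write $\kappa$ for the rescaled surface gravity of $\Sigma_b$. Let $\Omega$ be the region between $\Sigma_b$ and a coordinate sphere of large radius $R$. Below, $o(1)$ refers to taking the limit along the sequence and then letting $R\to\infty$. Integrating $\Delta u=-3\lambda u$ gives $\kappa|\Sigma_b|=4\pi\mm+o(1)$.

We integrate over $\Omega$ the identities
\[
\diver(u^{-1}\nabla w)=\dd,\qquad
\diver\big(u\nabla w-2w\nabla u\big)=u^2\dd+6\lambda uw .
\]
By \eqref{asym}, both vector fields have flux $-4\pi\sqrt\mm+o(1)$ through the outer sphere. Since $\Sigma_b$ is connected, $\int_{\Sigma_b}K\le4\pi$. Using \eqref{rob}, we obtain
\[
0\le\int_\Omega\dd\le\frac{2\pi}{\sqrt\kappa}-4\pi\sqrt\mm+o(1),\qquad
0\le2\kappa^{3/2}|\Sigma_b|-4\pi\sqrt\mm+o(1).
\]
The first inequality gives $\limsup\kappa\le1/(4\mm)$. The second then gives $\liminf\kappa\ge1/(4\mm)$. Hence $\kappa\to1/(4\mm)$, and $\dd$ vanishes on the end of $X^0$.

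This means that $\nabla u$ is an eigenvector of $W$ and that the other two eigenvalues coincide. The level sets of $u$ are therefore umbilic, with $|\nabla u|$ constant on each, and the end is Schwarzschild of mass $\mm$. As $\dist(\cdot,\Sigma_b)\ge u/\kappa$, the gradient flow of $u$ and analyticity extend this identification to the whole open exterior $\{u>0\}$.

\medskip
\noindent\textbf{Step 4}: convergence at the horizon.

Let $\Omega_\tau$ be the region between $\Sigma_b$ and the almost round level set $S_\tau$ of $u$ at a small height $\tau$. By \eqref{shen},
\[
\int_{\Omega_\tau}|W|^2\di\mu\le4\pi\kappa-\int_{S_\tau}W\Big(\nabla u,\frac{\nabla u}{|\nabla u|}\Big).
\]
The last integral converges to its Schwarzschild value $8\pi\mm^2/r^3$. This value tends to $\pi/\mm$ as $\tau\to0$, and $4\pi\kappa\to\pi/\mm$. So the curvature of the lift is small in $L^2$ over $\Omega_\tau$.

The lifts are non-collapsed by Bishop--Gromov. Since $|\nabla u|\le\kappa$, a ball of radius $\tau/\kappa$ centred in $\Omega_\tau$ lies in $\Omega_{2\tau}$. The $\eps$-regularity theorem for Einstein metrics \cite{BKN} now bounds the curvature near $\Sigma_b$. The convergence is therefore smooth up to the horizon.
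\end{proof}

\section{The sign of the tidal tensor}

\subsection{An upper bound}

\begin{proposition}\label{upper}
Along the sequence,
\begin{equation}\label{bound}
|W|\le\frac{Cm\,d^3}{\varrho^3(\varrho+d)^3}\qquad\text{on }\{\varrho\ge m\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $V(s)=\mu(B_s(p))$ and $\gamma(s)=s^2V(m)/(m^2V(s))$. Fix a small $\eta$ in Proposition \ref{near}. That proposition, \eqref{maxvol} and Bishop--Gromov give
\begin{equation}\label{growth}
c\,(s/s')^{2}\le\gamma(s')/\gamma(s)\le C(s/s')^{0.9}\qquad\text{for }m\le s\le s'\le4 .
\end{equation}
By the Gaussian heat kernel bounds \cite{JLZ}, the Green function $G(x,y)$ of $1-\Delta_\mu$ is comparable to
\[
\int_{\dist(x,y)}^4\frac{s\,\di s}{\mu(B_s(x))}.
\]
In particular $G(\cdot,p)$ is comparable to $\varrho^2/V(\varrho)$ on $\{\varrho\ge m\}$. Let $b\ge0$ vary by a bounded factor on dyadic intervals. Summation over dyadic annuli gives
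\begin{equation}\label{conv}
\int_{\{\varrho\ge m\}}G(x,\cdot)\frac{b(\varrho)}{\varrho^2}\,\di\mu\le C\int_m^4b(s)\min\Big\{1,\frac{\gamma(\varrho(x))}{\gamma(s)}\Big\}\frac{\di s}{s}.
\end{equation}

Given $\delta>0$, Lemma \ref{outer} and Proposition \ref{near} provide $R$ such that eventually $\varrho^2|W|\le\delta$ on $D=\{\varrho\ge Rm\}$. Put $F=(m^2|W|)^{1/3}$, which is bounded on $\partial_0D$. By \eqref{kato} and the maximum principle,
\begin{equation}\label{rep}
F(x)\le C_R\,\gamma(\varrho(x))+C\int_DG(x,\cdot)\,|W|F\,\di\mu\qquad\text{on }D .
\end{equation}
For $b=\gamma^{0.9}$, the right side of \eqref{conv} is at most $C\gamma(\varrho(x))^{0.9}$, with $C$ independent of $R$. Choosing $\delta$ small, we can absorb the integral in \eqref{rep} and obtain $F\le C\gamma(\varrho)^{0.9}$. By \eqref{growth} this gives
\[
\varrho^2|W|\le C(m/\varrho)^{0.43},\qquad \varrho^2|W|F\le C(m/\varrho)^{0.23}\gamma(\varrho).
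\]
A second application of \eqref{conv} and \eqref{rep} yields $F\le C\gamma(\varrho)$. In particular $\varrho^2|W|\le C(m/\varrho)^{0.7}$.

It remains to compute $V$. At radius $ad$, the potential $u$ is comparable to $d$ and $|\nabla u|\le C$. On the good annuli, $u$ changes at most like a power $\varrho^{\pm C\eta}$. Integrating $\Hess u=-u(W+g)$ inward along the gradient lines of $\rho$, we get
\[
|\nabla\ln u|\le Cd^{-1}(d/\varrho)^{C\eta}+Cm^{0.7}\varrho^{-1.7}\qquad\text{for }Rm\le\varrho\le ad .
\]
The integral of the right side over this range is bounded. So $u$ is comparable to $d$ there, and $V(s)$ is comparable to $s^3(s+d)$ for $m\le s\le4$. Thus $\gamma(s)$ is comparable to $md/(s(s+d))$, which proves \eqref{bound}.
\end{proof}

\subsection{The leading term}
In $\R^3$ or $\HH^3$, let $r$ be the distance from $p$. Set $\operatorname{sn}r=r$ in the first case and $\operatorname{sn}r=\sinh r$ in the second. Define
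\[
T_p=\frac{3\,\di r\otimes\nabla r-\mathrm{Id}}{(\operatorname{sn}r)^3}.
\]

\begin{lemma}\label{liouville}
Let $T$ be a trace-free Codazzi tensor on $\R^3\setminus\{p\}$ or $\HH^3\setminus\{p\}$ with $|T|\le C(\operatorname{sn}r)^{-3}$. Then $T$ is a constant multiple of $T_p$.
\end{lemma}

\begin{proof}
Let $-k$ be the curvature, with $k\in\{0,1\}$. The domain is simply connected, so $T=\Hess\Phi-k\Phi\,\mathrm{Id}$ for a function $\Phi$ with $\Delta\Phi=3k\Phi$; see \cite[Chapter 16]{Besse}. Integration along radial geodesics gives $\Phi=O(1/r)$ at $p$. Hence $\Phi$ is a multiple of the fundamental solution plus a smooth function, and $T'=T-\beta T_p$ is smooth for some $\beta\in\R$.

Simons' identity and the inequality $|\nabla T'|^2\ge\frac53|\nabla|T'||^2$ give $\Delta|T'|^{1/3}\ge-k|T'|^{1/3}$. Let $y(r)$ be the spherical mean of $|T'|^{1/3}$. Then $y\operatorname{sn}r$ is convex, non-negative and bounded, and it vanishes at $0$. It is therefore zero.
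\end{proof}

\begin{proposition}\label{monopole}
\begin{itemize}
\item[(i)] If $m\ll s\ll d$, the endomorphisms $s^3W/m$ subconverge at scale $s$ to $\beta T_p$ on $\R^3\setminus\{p\}$, with $\beta>0$.
\item[(ii)] At scale $d$, the endomorphisms $d^3W/m$ subconverge to $\beta u^{-3}T_p$ on $\mathbb M_\lambda\setminus\{p\}$, with $\beta>0$. Here $T_p$ refers to the optical metric, and the convergence is smooth up to the boundary.
\end{itemize}
\end{proposition}

\begin{proof}
On the lifts, $W$ solves the linear elliptic system $\delta W^+=0$. So \eqref{bound} gives smooth subconvergence. In case (i) the limit metric is flat and the limit potential is constant, by Proposition \ref{near}. In case (ii), $p$ is an interior point of $\mathbb M_\lambda$, and $u/(\varrho(\varrho+1))\le C/\sinh r$, where $r$ is the optical distance from $p$. In both cases Lemma \ref{liouville} identifies the limit up to the sign of $\beta$.

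To find the sign, start from the almost round sphere of area radius $\sigma_0=Rm$ in the Schwarzschild region. Let $S_\sigma$ be the immersed sphere obtained by moving it outward along normal geodesics by $\sigma-\sigma_0$. We consider $\sigma\le ad$. By \eqref{rho}, $\varrho$ is comparable to $\sigma$ on $S_\sigma$. Hence $|\Rm|\le C(1+m\sigma^{-3})$ there, with $C$ independent of large $R$ and small $a$.

Write the shape operator of $S_\sigma$ as $\sigma^{-1}\mathrm{Id}+B$. Initially $|B|\le Cm/\sigma_0^2$. The Riccati equation $(\sigma^2B)'=-\sigma^2\big(B^2+\Rm(\cdot,n)n\big)$ then gives
\[
\sigma^2|B|\le Cm\big(1+\ln(\sigma/\sigma_0)\big)+C\sigma^3 .
\]
Let $I(\sigma)=\sigma\int_{S_\sigma}W(n,n)$. Since $W$ is trace-free and divergence-free, $I'=\sigma\int_{S_\sigma}\langle W,B\rangle$. Therefore
\[
|I(\sigma)-I(\sigma_0)|\le Cm\,(R^{-1}+\sigma^2),\qquad I(\sigma_0)=8\pi m\,(1+o(1)).
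\]
For large $R$ and small $a$ we conclude that $I\ge4\pi m$ for all $\sigma\le ad$.

In either limit the spheres $S_\sigma$ have bounded area, and their normals converge to the radial direction from $p$. Taking $\sigma=s$ in (i), and $\sigma=ad$ with $a$ small in (ii), we obtain $\beta>0$.
\end{proof}

\subsection{Balance of forces}
The next lemma expresses the fact that an isolated black hole cannot be accelerated.

\begin{lemma}\label{force}
The distance $d$ is bounded away from zero.
\end{lemma}

\begin{proof}
Suppose $d\to0$ and rescale by $d$. The limit is the half-space. Its function $v=1/u$ satisfies $\Hess v=v\,\mathrm{Id}$ on $\HH^3$, and $A=\nabla v(p)\neq0$.

Fix a small optical sphere $S$ about $p$, of radius $r$. Let $P_0$ be the value of $P$ at one point of $S$, so that $P_0\to1$, and put $\epsilon=m/d$. By \eqref{optical} and Proposition \ref{monopole}, near $S$ we have
\[
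\epsilon^{-1}(\bar K+P_0\,\mathrm{Id})\to\mathcal S=2\beta vT_p-q\,\mathrm{Id},\qquad \di q=2\beta T_p(\di v).
\]

Consider the connection
\[
D_Y(\zeta,\varphi)=\big(\bar\nabla_Y\zeta+\sqrt{P_0}\,\varphi Y,\ Y\varphi+\sqrt{P_0}\,\bar g(Y,\zeta)\big)
\]
on $TM\oplus\R$. Up to sign, its curvature on a pair $Y_1,Y_2$ is the infinitesimal rotation with axis $(\bar K+P_0)(Y_1\times Y_2)$, so it is $O(\epsilon)$. Using radial gauges on two hemispheres, we obtain a trivialization over $S$ with connection form $\mathcal A=O(\epsilon)$. The integral over $S$ of the curvature $\di\mathcal A+\mathcal A\wedge\mathcal A$ is then $O(\epsilon^2)$.

Divide by $\epsilon$ and pass to the limit. We find that the rotations of $\HH^3$ with axes $\mathcal S(n)$ integrate to zero over $S$. These axes are radial, so they all pass through $p$. Hence
\[
\int_S\mathcal S(n,n)\,n=0\qquad\text{in }T_p\HH^3 .
\]

Now $v=v(p)\cosh r+\langle A,n\rangle\sinh r$. The first term, and the additive constant in $q$, contribute nothing to the integral, by symmetry. The second term contributes $-2\beta\langle A,n\rangle r^{-2}+O(1)$ to $q$. It therefore contributes $6\beta\langle A,n\rangle r^{-2}+O(1)$ to $\mathcal S(n,n)$. Letting $r\to0$ gives $8\pi\beta A=0$, a contradiction.
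\end{proof}

\begin{proposition}\label{positive}
Eventually $\det W>0$ everywhere on $M$.
\end{proposition}

\begin{proof}
Otherwise choose points $x$ with $\det W(x)\le0$. After passing to a subsequence, one of three cases occurs.

If $\varrho(x)/m$ is bounded, we contradict Proposition \ref{near}. If $m\ll\varrho(x)\ll1$, we contradict Proposition \ref{monopole}(i), in view of Lemma \ref{force}. If $\varrho(x)$ is bounded below, we contradict Proposition \ref{monopole}(ii). Indeed, the limit there has eigenvalues $\beta(u\sinh r)^{-3}(2,-1,-1)$, and $u\sinh r$ extends continuously and positively to the boundary of the hemisphere.
\end{proof}

\section{Rigidity}

\begin{proof}[Proof of Theorem \ref{thmC}]
We may assume that $M$ is orientable.

\medskip
\noindent\textbf{Step 1}: $W$ has a double eigenvalue.

The largest eigenvalue $\alpha$ of $W^+$ is simple, and the other two are negative. Consider the metric $h'=\alpha^{2/3}h$ on the lift. Let $\alpha'$ be the largest eigenvalue of its self-dual Weyl tensor, and $\omega$ a corresponding eigenform with $|\omega|^2=2$, defined up to sign.

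In \cite{LeBrun}, the Weitzenb\"ock formula for $\alpha^{-1/3}W^+$ is paired with $\omega\otimes\omega$. Before integration, that computation reads, in the metric $h'$,
\[
\tfrac12|\nabla\omega|^2+3|\di\omega|^2+\alpha^{-1/3}\big(4|W^+|^2-6\alpha'^2\big)\le\diver\Xi .
\]
Here $\Xi$ is a smooth vector field determined locally by the metric.

The lift may have conical singularities. However, near each horizon it is smooth for a suitable period of $\theta$. So $\Xi$ is bounded, and its flux through $\{u=\tau\}$ tends to zero with $\tau$. Each term on the left is non-negative, so integration shows that all of them vanish. Hence $W$ has eigenvalues $\alpha(1,-\frac12,-\frac12)$.

\medskip
\noindent\textbf{Step 2}: the potential is constant on the leaves.

Write the eigenvalues of $T$ as $(2t,-t,-t)$, and let $e$ be the $\bar g$-unit simple eigenvector. By the Codazzi equation \cite[Chapter 16]{Besse}, $t$ is constant along $e^\perp$, and $\bar g$ is locally a warped product $\di s^2+\phi(s)^2g_0$ with $e=\partial_s$. Near a horizon $t=\alpha u^3/2$, so the leaves there are closed surfaces.

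Let $S$ be such a leaf. On $e^\perp$, the tensor
\[
\overline{\Hess}\,v=-v^2\Hess u+v^3|\nabla u|^2g
\]
is a multiple of the metric. Since $S$ is umbilic, $\nabla^Sv$ is a conformal vector field on $S$. The Gauss equation and \eqref{optical} give
\[
K_S=4tv-P+(\phi'/\phi)^2,\qquad \di K_S=6t\,\di v\quad\text{along }S .
\]
The Kazdan--Warner identity \cite{KW} now yields
\[
0=\int_S\langle\nabla K_S,\nabla v\rangle=6t\int_S|\nabla v|^2 .
\]
So $v$ and $K_S$ are constant on $S$. Near the horizon, $g$ is thus a warped product with fibres of constant curvature, and is locally conformally flat. By analyticity this holds on all of $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
If the statement fails, there is a sequence as in Section 3, none of whose members is Schwarzschild--de Sitter. By Proposition \ref{positive} and Theorem \ref{thmC}, its members are eventually locally conformally flat. By \cite{Kob,Laf} they are covered by the hemisphere, the cylinder or a Schwarzschild--de Sitter triple; see also \cite[Theorem 1]{Ambrozio}.

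The hemisphere has $W=0$, and the horizons of the cylinder have area $4\pi/3$. The horizons of a non-trivial quotient of Schwarzschild--de Sitter have area at most $2\pi$. So the members of the sequence are eventually Schwarzschild--de Sitter, a contradiction.
\end{proof}

\section{Hot black holes}

\begin{proof}[Proof of Theorem \ref{thmB}]
Consider a sequence of orientable triples with $\kappa_c=1$, $\kappa_b\to\infty$ and $|\Sigma_c|\ge4\pi/3+\delta$. By Theorem \ref{thmA}, it suffices to show that $|\Sigma_c|\to4\pi$ along a subsequence.

By \eqref{bishop}, $|\Sigma_c|\le4\pi$, and by Lemma \ref{frankel}, $\diam\Sigma_b\to0$. Define $p$, $\varrho$ and $d$ as before. For $i=1,2$, let $\chi_i$ be a cut-off function that vanishes on $\{\varrho\le is\}$, equals $1$ on $\{\varrho\ge(i+1)s\}$, and satisfies $|\nabla\chi_i|\le C/s$.

\medskip
\noindent\textbf{Step 1}: removing the black hole.

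We claim that for every $\tau>0$ there is a fixed $s\in(0,\tau)$ such that eventually
\begin{equation}\label{errors}
\int|\nabla\chi_1||W||\nabla\ln u|\,\di\mu+\int|\nabla\chi_2|^2|W|^{2/3}\di\mu+\int_{\Sigma_c}(1-\chi_1)+\Big|\int_{\Sigma_c}\chi_1K-4\pi k\Big|<\tau
\end{equation}
for some integer $k\le1$.

Suppose first that $d$ is bounded below. For small $s$ the third term vanishes, and so does the fourth, by Gauss--Bonnet. By Lemma \ref{bdry}, $u$ is bounded on a ball of definite size centred on $\Sigma_c$. By Lemma \ref{sup} it is then bounded on $M$. Lemma \ref{hopf} with $\Omega=M$ gives $K\ge c\kappa_b^2$ on $\Sigma_b$, so $\kappa_b|\Sigma_b|\to0$.

By \eqref{flux}, the distribution $(\Delta_\mu\ln u+3)\mu$ is the sum of the area measures of the horizons, weighted by their surface gravities. Green's representation and the heat kernel gradient bounds of \cite{JLZ} therefore give
\[
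|\nabla\ln u|\le C+o(1)\qquad\text{on }\{s/2\le\varrho\le4s\},
\]
with $C$ independent of small $s$. The elliptic estimates behind \eqref{interior} then give $|W|\le C/s$ on $\{s\le\varrho\le3s\}$. Doubling and \eqref{interior} give $\mu(B_{3s}(p))\le Cs^3$. The first two terms of \eqref{errors} are thus at most $Cs$ and $Cs^{1/3}$.

Suppose next that $d\to0$, and let $X$ be the measured limit. The ratio $\mu(B_s(p))/V_0(s)$ in $X$ is monotone and lies in $[\frac13,1]$. So tangent cones of $X$ at $p$ are metric measure cones \cite{DG}. Their links are connected, being $\mathrm{RCD}(2,3)$ spaces \cite{Ketterer}.

By Lemma \ref{bdry}, the surface $\Sigma_c$ crosses every small annulus about $p$, and the rescaled curvature is bounded on such annuli. As in Lemma \ref{outer}, the lifts converge smoothly away from the vertex. The limit is a Ricci-flat cone of dimension four, hence flat, and it is $\R^4$ by Lemma \ref{ale}(i).

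For a suitable small $s$, the rescaled annulus $\{s/2\le\varrho\le4s\}$ is therefore as close as we wish to an annulus in the half-space. This makes the first two terms of \eqref{errors} small. The third is at most $Cs^2$ by \eqref{flux}. The fourth is small by Gauss--Bonnet, since $\Sigma_c$ meets this region in a single almost Euclidean annulus. The claim is proved.

\medskip
\noindent\textbf{Step 2}: the tidal tensor tends to zero.

We follow the gap argument of \cite{GL,Ambrozio}. By \eqref{shen},
\begin{equation}\label{cutshen}
\int\chi_1|W|^2\di\mu=\int_{\Sigma_c}\chi_1(K-1)+\int W(\nabla\ln u,\nabla\chi_1)\,\di\mu\le4\pi-|\Sigma_c|+C\tau .
\end{equation}
Let $\mu_1=\mu/\mu(M)$. Since $\mu(M)\ge|\Sigma_c|/3$ and $|\Sigma_c|\ge4\pi/3+\delta$, for small $\tau$ we get
\[
\int\chi_1|W|^2\di\mu_1\le6-c_\delta .
\]

Put $\varphi=\chi_2|W|^{1/3}$. We test \eqref{kato} with $\chi_2\varphi$ and use the sharp Sobolev inequality of $\mathrm{RCD}(3,4)$ spaces \cite{Profeta}. With norms taken with respect to $\mu_1$,
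\[
2\|\varphi\|_4^2\le\|\nabla\varphi\|_2^2+2\|\varphi\|_2^2\le\frac{\sqrt6}{3}\sqrt{6-c_\delta}\;\|\varphi\|_4^2+C\tau .
\]
Hence $\|\varphi\|_4^2\le C_\delta\tau$. Since $\tau$ is arbitrary, Lemma \ref{bdry} and local elliptic estimates show that $W\to0$ uniformly on $\{\varrho\ge s\}$, for each fixed $s>0$.

In particular $K\to1$ on the support of $\chi_1$ in $\Sigma_c$. By \eqref{errors}, the limit of $|\Sigma_c|$ is an integer multiple of $4\pi$. It lies in $(4\pi/3,4\pi]$, so it equals $4\pi$.
\end{proof}

\end{document}
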